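\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bK}{\mathbf K}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Dimension-free estimates for maximal functions on products of homogeneous spaces and on arbitrary lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Hardy--Littlewood maximal operator on an $\ell^q$-product of homogeneous doubling graphs ($q$ an integer), or of homogeneous doubling geodesic spaces, is bounded on $L^p$ for all $p>1$, with a constant independent of the number of factors. The case of $\Z^d$ is the recent solution of Stein's question by Hormozi, Niksi\'nski and Wr\'obel. Our proof needs no Fourier transform on the factors and covers powers of every group of polynomial growth. We also determine all finite graphs whose Cartesian powers have a dimension-free spherical maximal function. Finally, for Euclidean balls in an arbitrary lattice of rank $d$ we prove a dimension-free $\ell^2$ estimate for radii above $d^{1/4}$ times the covering radius, and we show that this threshold is optimal.
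\end{abstract}

\section{Introduction}

\subsection{Statement of the results}

Let $(X,\rho,m)$ be a metric measure space with at least two points, whose closed balls satisfy
\begin{equation}\label{eq:hom}
 m(B(x,r))=V(r)\in(0,\infty),\qquad V(2r)\le DV(r),\qquad x\in X,\ r>0.
\end{equation}
In particular, the measure of a ball does not depend on its center. We write $X\in\mathfrak G(D)$ if $X$ is a connected graph with the path metric and the counting measure. We write $X\in\mathfrak L(D)$ if $X$ is a geodesic space with a Borel measure. Given such spaces $X_1,\dots,X_d$ and $1\le q<\infty$, equip $\mathbf X=X_1\times\dots\times X_d$ with the product measure and put
\[
 H(x,y)=\sum_{i=1}^d\rho_i(x_i,y_i)^q,\qquad x,y\in\mathbf X.
\]
Let $\mathcal M_sf(x)$ be the average of $f$ over the ball $\{y:H(x,y)\le s\}$, and let $\mathcal M_*f=\sup_{s>0}|\mathcal M_sf|$.

\begin{theorem}\label{thm:product}
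Suppose that either $X_1,\dots,X_d\in\mathfrak G(D)$ and $q$ is a positive integer, or $X_1,\dots,X_d\in\mathfrak L(D)$ and $1\le q<\infty$. Then for every $1<p\le\infty$
\[
 \|\mathcal M_*f\|_{L^p(\mathbf X)}\le C\|f\|_{L^p(\mathbf X)},
\]
where $C$ depends only on $p$, $q$ and $D$.
\end{theorem}

For $X_i=\Z$ and $q=2$ this is the theorem of Hormozi, Niksi\'nski and Wr\'obel \cite[Theorem~1]{HNW}, which answered a question of E.~M.~Stein. For $X_i=\R$ it gives the theorems of Stein \cite{Stein82,SS} and M\"uller \cite{Muller}. In general the factors need not be commutative, need not be groups, and need not coincide. Theorem~\ref{thm:product} applies, for instance, to
\begin{itemize}
\item powers of any Cayley graph of any group of polynomial growth;
\item the groups $\Z/m_1\times\dots\times\Z/m_d$ with the Lee or the Euclidean metric, uniformly in all the $m_i$;
\item powers of any Carnot group with a Carnot--Carath\'eodory metric;
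\item Riemannian products of homogeneous manifolds of bounded dimension and nonnegative Ricci curvature, whatever their sizes.
\end{itemize}

For powers of a finite graph we can also treat spheres, and homogeneity is then necessary as well as sufficient. Take $X_i=X$ and $q=1$, so that $H$ is the path metric of the Cartesian power $X^d$. Let $\mathcal A_*f(x)$ be the supremum of the averages of $|f|$ over the nonempty spheres $\{y:H(x,y)=n\}$. The graph $X$ is called \emph{distance degree regular} if, for every $j$, the number of vertices at distance $j$ from $x$ is independent of $x$. All vertex-transitive graphs and all distance-regular graphs have this property.

\begin{theorem}\label{thm:sphere}
Let $X$ be a finite connected graph with at least two vertices, and let $1<p<\infty$. If $X$ is distance degree regular, then
\[
 \sup_{d\ge1}\|\mathcal A_*\|_{\ell^p(X^d)\to\ell^p(X^d)}<\infty.
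\]
Otherwise there is $\lambda>1$ such that the norms of $\mathcal A_*$ and $\mathcal M_*$ on $\ell^p(X^d)$ are at least $\lambda^d$ for every $d$.
\end{theorem}

Our last result assumes no product structure. Let $\Lambda\subset\R^d$ be a lattice of full rank with covering radius $\mu(\Lambda)=\max_{z\in\R^d}\operatorname{dist}(z,\Lambda)$. Let $M_r^\Lambda f(x)$ be the average of $f$ over $\{y\in\Lambda:|x-y|\le r\}$. For $a>0$ denote by $\mathsf N_p(a)$ the best constant such that
\[
 \Big\|\sup_{r\ge a\,d^{1/4}\mu(\Lambda)}|M^\Lambda_rf|\Big\|_{\ell^p(\Lambda)}\le\mathsf N_p(a)\|f\|_{\ell^p(\Lambda)}
\]
holds in all dimensions $d$ and for all lattices $\Lambda$.

\begin{theorem}\label{thm:lattice}
Let $2\le p<\infty$. Then $\mathsf N_p(a)<\infty$ for every $a>0$, and $\mathsf N_p(a)\to\infty$ as $a\to0$.
\end{theorem}

After a linear change of variables this is a statement about all ellipsoids in $\Z^d$. For example, if an ellipsoid $E$ contains $[-1/2,1/2]^d$, then the discrete maximal function over the dilates $tE$ with $t\ge d^{1/4}$ is bounded on $\ell^2(\Z^d)$ by an absolute constant.

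\begin{remark}
Several cases are not treated here: the endpoint $p=1$, non-integer $q$ on graphs, spheres in products of infinite graphs, and $p<2$ in Theorem~\ref{thm:lattice}. In particular, the spherical theorem of \cite{HNW} on $\Z^d$ is not contained in our results.
\end{remark}

\subsection{A brief history}

Stein's theorem for Euclidean balls was extended to all symmetric convex bodies in $\R^d$ for $p>3/2$ by Bourgain \cite{Bou1,Bou2} and Carbery \cite{Carbery}. Zienkiewicz \cite{Z} proved an analogue on the Heisenberg groups $\mathbb H^n$. The discrete theory was started by Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW1,BMSW2}. Further results concern small radii \cite{NW}, discrete Gaussians \cite{MSW}, cross-polytopes \cite{KNW} and $1$-symmetric bodies \cite{N}. Stein's question on Euclidean balls in $\Z^d$ was settled in \cite{HNW}; a related proof is given by Jin and Su \cite{JS}. Both proofs estimate Fourier multipliers by means of theta functions, and both rely on \cite{MSW} and on the continuous theorem.

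Harrow, Kolla and Schulman \cite{HKS} proved a dimension-free $\ell^2$ bound for spherical means on the hypercube and raised the question of other Cartesian powers. Their bound was extended to $p>1$ by Krause \cite{Krause}, and to powers of complete graphs by Greenblatt, Kolla and Krause \cite{GKK}. Greenblatt \cite{G} found exponential growth for powers of trees and of certain related graphs. Theorem~\ref{thm:sphere} decides the question for every finite graph.

It was shown in \cite[Theorem~2]{BMSW1} that the discrete maximal functions of the ellipsoids $\sum\lambda_i^2x_i^2\le1$, with $1\le\lambda_1<\dots<\lambda_d<\sqrt2$, are not uniformly bounded. So the edges in Theorem~\ref{thm:product} cannot be given arbitrary lengths. That example lives at the smallest radii. In the positive direction, the comparison principle \cite[Theorem~1]{BMSW1} applies to an ellipsoid containing the unit cube when $t\gtrsim d$. Theorem~\ref{thm:lattice} lowers this to $d^{1/4}$ and exhibits a second obstruction at exactly that scale.

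\subsection{Our methods and the structure of the paper}

In a single factor put $h=\rho^q$ and define
\[
 Z(w)=\int e^{-wh(x,y)}\dd m(y),\qquad k_w(x,y)=\frac{e^{-wh(x,y)}}{Z(w)}.
\]
By \eqref{eq:hom}, $Z(w)$ does not depend on $x$. Let $K_w$ be the operator with kernel $k_w$. Let $\bZ(w)$ be the product of the functions $Z(w)$ over the factors, and let $\bK_w$ be the tensor product of the operators $K_w$. Put $\tau(t)=\min\{t,1\}$ for graphs and $\tau(t)=t$ for geodesic spaces, and set
\begin{equation}\label{eq:Kstar}
 \bK_*^\varepsilon f=\sup_{t}\ \sup_{|\theta|\le\varepsilon}\big|\bK_{t+i\theta\tau(t)}f\big|,
\end{equation}
where $t$ ranges over $(0,\infty)$.

\begin{proposition}\label{prop:sector}
Under the assumptions of Theorem~\ref{thm:product}, for every $1<p\le2$ there are $\varepsilon,C>0$, depending only on $p,q,D$, such that $\|\bK_*^\varepsilon f\|_p\le C\|f\|_p$.
\end{proposition}

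From \cite{HNW} we take the idea of comparing balls with such Gibbs kernels at a saddle point, as well as the importance of contractivity at complex parameters. We depart from that paper in three ways.

First, we majorize the ball by a function of $H$ with compactly supported Fourier transform. Apart from boundedly many radii, this gives the \emph{pointwise} bound $\mathcal M_sf\lesssim\bK_*^\varepsilon f$. There are no minor arcs and no remainders to sum.

Second, contractivity of $K_w$ comes from comparing Dirichlet forms, not from Jacobi's product formula. Only doubling and the existence of geodesics are used.

Third, the operators $K_t$ need not commute, so we have no joint spectrum at our disposal. Instead we build a symmetric Markov semigroup out of the Dirichlet forms and use its Littlewood--Paley theory. The passage to $p<2$ then follows the bootstrap of Nagel, Stein and Wainger \cite{NSW} and Carbery \cite{Carbery}.

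Theorems~\ref{thm:product}, \ref{thm:sphere} and \ref{thm:lattice} are proved in Sections~\ref{sec:product}, \ref{sec:sphere} and \ref{sec:lattice}, respectively. In Section~\ref{sec:lattice} the role of the product structure is taken by a correlation inequality of Regev and Stephens-Davidowitz \cite{RSD}.

\subsection{Notation}

\begin{enumerate}
\item We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $L^2$. In Section~\ref{sec:product} implicit constants may depend on $p,q,D$. They never depend on $d$.
\item For real $t$, $\PP_t$ is the probability measure $e^{-tH(x,y)}\dd m(y)/\bZ(t)$, and $\E_t$ is the corresponding expectation. Under $\PP_t$ the summands of $H$ are independent, and their laws do not depend on $x$.
\item A \emph{Markov operator} is self-adjoint, preserves positivity and constants, and is a contraction on every $L^p$. A \emph{Dirichlet form} is $\cE(f)=\langle Lf,f\rangle$, where $L$ is a finite nonnegative combination of operators $I-N$ with $N$ Markov.
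\item We put $\cD_w(f)=\|f\|^2-\|K_wf\|^2$. Note that $K_w^*=K_{\bar w}$.
\item Maximal inequalities are proved for bounded $f$ with bounded support, which suffices.
\end{enumerate}

\section{Products of homogeneous spaces}\label{sec:product}

\subsection{Proof of Theorem~\ref{thm:product}, assuming Proposition~\ref{prop:sector}}

The first lemma uses only that the law of $H(x,\cdot)$ is independent of $x$. It will be applied in all three sections.

\begin{lemma}\label{lem:dom}
Let $f\ge0$, $\varepsilon>0$ and $0<\tau\le t$, and put $\cZ=\E_t[e^{-t(s-H)}\one_{H\le s}]$. Then
\begin{equation}\label{eq:dom}
 \mathcal M_sf(x)\le\frac{C_\varepsilon}{\cZ\,\bZ(t)}\int_{-\varepsilon}^{\varepsilon}\Big|\int e^{-(t+i\theta\tau)H(x,y)}f(y)\dd m(y)\Big|\dd\theta .
\end{equation}
The same bound holds for the average over $\{H=s\}$ with $\cZ=\PP_t(H=s)>0$, and in that case the condition $\tau\le t$ is not needed.
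\end{lemma}

\begin{proof}
Let $P$ be a large multiple of the convolution of $e^{-|u|}$ with $u^{-2}\sin^2(\varepsilon u/2)$. Then $P(u)\ge e^{-|u|}$, and $P(u)=\int_{-\varepsilon}^\varepsilon\omega(\theta)e^{-i\theta u}\dd\theta$ with $|\omega|\le C_\varepsilon$. The function $e^{-t(H-s)}P(\tau(H-s))$ is nonnegative. It is at least $1$ where $H=s$, and also where $H\le s$ if $\tau\le t$. The ball, respectively the sphere, has measure $\cZ\,\bZ(t)e^{ts}$. Inserting the formula for $P$ gives \eqref{eq:dom}.
\end{proof}

\begin{lemma}\label{lem:prob}
Let $Y_1,\dots,Y_d$ be independent, with $\E|Y_i-\E Y_i|^3\le A\Var Y_i$. Put $S=\sum(Y_i-\E Y_i)$ and $\kappa=\Var S$. There are $b,c>0$, depending only on $A$, such that:
\begin{enumerate}
\item[(i)] $|\E e^{i\theta S}|\le e^{-\kappa\theta^2/4}$ for $|\theta|\le c$;
\item[(ii)] $\PP(|S|\le b)\ge c(1+\kappa)^{-1/2}$;
\item[(iii)] if the $Y_i$ are integer valued, $\Var Y_i\le A\,\PP(Y_i=0)\PP(Y_i=1)$, $\sum\E Y_i\in\Z$ and $\kappa\ge b$, then $\PP(S=0)\ge c\kappa^{-1/2}$.
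\end{enumerate}
\end{lemma}

\begin{proof}
If $Y_i'$ is an independent copy of $Y_i$, then
\[
 |\E e^{i\theta Y_i}|^2=\E\cos\theta(Y_i-Y_i')\le1-\theta^2(1-\tfrac43A|\theta|)\Var Y_i,
\]
which gives (i). For (ii), use Chebyshev's inequality if $\kappa\le b^2/2$. Otherwise the Berry--Esseen theorem gives the lower bound $(c'b-CA)\kappa^{-1/2}$, with absolute $c',C>0$, and we take $b$ large.

In (iii) we have $|\E e^{i\theta Y_i}|^2\le1-2A^{-1}(1-\cos\theta)\Var Y_i$. Hence $|\E e^{i\theta S}|\le e^{-c\kappa\theta^2}$ on all of $[-\pi,\pi]$. By Fourier inversion, Lyapunov's central limit theorem and dominated convergence, $\sqrt\kappa\,\PP(S=0)\to(2\pi)^{-1/2}$ uniformly as $\kappa\to\infty$.
\end{proof}

We next record the basic estimates in one factor. For $t>0$ let
\[
 \tau=\tau(t),\qquad R=\tau^{-1/q},\qquad\eta=e^{-t/\tau},\qquad\sigma(t)=\eta R^2 .
\]
We call $t$ \emph{sparse} if the factors are graphs and $t>1$. Then $R=\tau=1$, $\eta=e^{-t}$ and $V(R)\le D$. In all other cases $\tau=t$ and $\eta=e^{-1}$. Summing over dyadic annuli and using \eqref{eq:hom}, we get
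\begin{equation}\label{eq:basic}
 Z(t)\asymp V(R),\qquad\int e^{-\tau h/2}\dd m\lesssim V(R),\qquad
 k_t(x,y)\lesssim\frac{\eta}{V(R)}e^{-\tau h(x,y)}\quad(x\ne y).
\end{equation}
For sparse $t$ the last bound holds because $e^{-th}\le e^{1-t}e^{-h}$ when $h\ge1$.

\begin{lemma}\label{lem:moment}
Under $\PP_t$ the variable $Y=\tau h$ satisfies $\E_t|Y-\E_tY|^3\lesssim\Var Y$. If the factor is a graph and $t\ge1$, then $\PP_t(h=0)\asymp1$ and $\PP_t(h=1)\asymp\E_th\asymp\Var h\asymp e^{-t}$.
\end{lemma}

\begin{proof}
Fix $x$ and let $r=\min\{R,\sup_y\rho(x,y)\}$, so that $V(r)=V(R)$. There is $y$ with $r/2\le\rho(x,y)\le r$. The balls $B(x,r/8)$ and $B(y,r/8)$ have probabilities $\gtrsim1$ and $\gtrsim\eta$, respectively; for sparse $t$ they are single vertices. The values of $Y$ on these two balls differ by $\gtrsim(r/R)^q$. Hence $\Var Y\gtrsim\eta(r/R)^{2q}$.

On the other hand, $\E_tY^3\lesssim\eta(r/R)^{3q}$. This follows from \eqref{eq:basic} if $r=R$. If $r<R$, it holds because $Y\le(r/R)^q$ and $\eta=e^{-1}$. This proves the first claim. The second is immediate from \eqref{eq:basic}.
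\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
By interpolation with $L^\infty$ we may assume that $1<p\le2$, and clearly also that $f\ge0$. Apply Lemma~\ref{lem:prob} to $Y_i=\tau h_i$, so that $\kappa=\kappa(t)=\tau^2\Var H$. Take $\varepsilon$ as in Proposition~\ref{prop:sector}, with $\varepsilon\le c$. Part (i) gives $|\bZ(t+i\theta\tau)|\le e^{-\kappa\theta^2/4}\bZ(t)$ for $|\theta|\le\varepsilon$. So Lemma~\ref{lem:dom} yields
\[
 \mathcal M_sf\lesssim\frac{\bK_*^\varepsilon f}{\cZ\sqrt{1+\kappa}}\qquad\text{for all }s,t>0 .
\]
Call $s$ good if some $t$ satisfies $\cZ\gtrsim(1+\kappa)^{-1/2}$. Proposition~\ref{prop:sector} controls the supremum over all good $s$.

Suppose that $s=\E_tH+b/t$ for some $t$ with $\tau(t)=t$. On the event $|tH-\E_t(tH)|\le b$ we have $0\le t(s-H)\le2b$. So $s$ is good by Lemma~\ref{lem:prob}(ii). The function $\E_tH+b/t$ is continuous and tends to $\infty$ as $t\to0$. For geodesic spaces it tends to $0$ as $t\to\infty$, so every $s>0$ is good.

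For graphs this argument covers $s\ge\E_1H+b$, and only integers $s\ge0$ need to be considered. If $1\le s\le\E_1H$, choose $t\ge1$ with $\E_tH=s$. By Lemma~\ref{lem:moment} we have $\kappa\asymp de^{-t}\asymp s$. Since $\cZ\ge\PP_t(H=s)$, Lemma~\ref{lem:prob}(iii) shows that $s$ is good once it exceeds a constant. Only $O(1)$ integers remain, and each $\mathcal M_s$ is a contraction on $L^p$.
\end{proof}

\subsection{A maximal inequality for tensor products}

The following criterion will also be used in Section~\ref{sec:sphere}. There $t$ ranges over $[0,\infty)$, with $\tau(t)=1$ and $\sigma(t)=e^{-t}$, and \eqref{eq:Kstar} is understood accordingly.

We say that a factor satisfies \emph{condition} (F), with constants $A\ge1$ and $\delta>0$, if there are a Markov operator $K_\circ$ and Dirichlet forms $\cE_t$ with the following properties. Whenever $|w-t|\le\delta\tau(t)$, the operator $K_w$ is defined and
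\begin{align}
 \cE_t(f)&\le A\,\cD_w(f),\tag{F1}\\
 |\langle(K_w-K_\circ)f,g\rangle|^2&\le A\,\cE_t(f)\cE_t(g),\tag{F2}\\
 \cE_{t'}(K_wf)&\le A\frac{\sigma(t')}{\sigma(t)}\cD_w(f)\qquad\text{for all }t'\ge t.\tag{F3}
\end{align}
By (F1), $K_w$ is a contraction on $L^2$.

\begin{proposition}\label{prop:tensor}
Suppose that all factors satisfy {\rm(F)} with the same $A$ and $\delta$. Then for $1<p\le2$ there are $\varepsilon,C>0$, depending only on $p,q,A,\delta$, such that $\|\bK_*^\varepsilon f\|_p\le C\|f\|_p$.
\end{proposition}

We use two theorems of Stein \cite[Chapter~III, \S3 and Chapter~IV, Theorem~10]{Stein70}. If $(P_u)$ is a strongly continuous semigroup of Markov operators and $1<p<\infty$, then the $L^p$ norms of $\sup_u|P_uf|$ and of $(\int_0^\infty u|\partial_uP_uf|^2\dd u)^{1/2}$ are at most $C_p\|f\|_p$.

\begin{proof}
Fix $t_1>\dots>t_J$ with $\sigma(t_{k+1})=4\sigma(t_k)$, and fix $|\zeta|\le\delta$. Put $w_k=t_k+\zeta\tau(t_k)$ and $T_k=\bK_{w_k}$. Let $T_\circ$ be the tensor product of the operators $K_\circ$. A superscript $(i)$ means that an operator or a form acts in the $i$-th variable. Let $\mathcal B_k$ be the operator of the form $\sum_i\cE^{(i)}_{t_k}$. No constant below depends on $J$.

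\emph{Step 1: tensorization.} We claim that
\begin{equation}\label{eq:tens}
 \|(T_k-T_\circ)f\|^2\le A^2\langle\mathcal B_kf,f\rangle,\qquad
 \langle\mathcal B_jT_k^*g,T_k^*g\rangle\le A4^{j-k}\|g\|^2\quad(j\le k).
\end{equation}
Write $w=w_k$, and put
\[
 g_i=K^{(1)}_{\bar w}\cdots K^{(i-1)}_{\bar w}g,\qquad f_i=K_\circ^{(i+1)}\cdots K_\circ^{(d)}f .
\]
Then $\sum_i\cD^{(i)}_{\bar w}(g_i)=\sum_i(\|g_i\|^2-\|g_{i+1}\|^2)\le\|g\|^2$. Also, a contraction acting in the other variables does not increase a form $\cE^{(i)}$. Telescoping and using (F2) and (F1), we obtain
\[
 |\langle(T_k-T_\circ)f,g\rangle|
 =\Big|\sum_i\langle(K_w^{(i)}-K_\circ^{(i)})f_i,g_i\rangle\Big|
 \le A\sum_i\cE^{(i)}_{t_k}(f)^{1/2}\,\cD^{(i)}_{\bar w}(g_i)^{1/2}.
\]
The Cauchy--Schwarz inequality gives the first bound in \eqref{eq:tens}. For the second, sum over $i$ the estimate
\[
 \cE^{(i)}_{t_j}(T_k^*g)\le\cE^{(i)}_{t_j}(K^{(i)}_{\bar w}g_i)\le A4^{j-k}\cD^{(i)}_{\bar w}(g_i),
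\]
which follows from (F3).

\emph{Step 2: a reference semigroup.} Define
\[
 \cL=\sum_{j=1}^J2^{-j}(I-e^{-\mathcal B_j}),\qquad P_u=e^{-u\cL},\qquad E_k=T_k-T_\circ P_{2^k}.
\]
The operators $e^{-\mathcal B_j}$ are Markov, and hence so are the $P_u$. Split $f$ according to whether $\mathcal B_k\le1$ or $\mathcal B_k>1$. Using \eqref{eq:tens} and $\|T_k-T_\circ\|\le2$, we get
\begin{equation}\label{eq:low}
 \|(T_k-T_\circ)f\|^2\lesssim\langle(I-e^{-\mathcal B_k})f,f\rangle\le2^k\langle\cL f,f\rangle .
\end{equation}
Since $I-e^{-\mathcal B_j}\le\min\{I,\mathcal B_j\}$, \eqref{eq:tens} also gives
\begin{equation}\label{eq:high}
 \|T_k\cL^{1/2}\|^2=\|\cL^{1/2}T_k^*\|^2\le A\sum_{j\le k}2^{-j}4^{j-k}+\sum_{j>k}2^{-j}\lesssim2^{-k}.
\end{equation}
Let $\psi(u)=\min\{u,1/u\}^{1/2}$. Apply \eqref{eq:low} on the spectral subspace $2^k\cL\le1$ and \eqref{eq:high} on its complement. This gives
\begin{equation}\label{eq:Ek}
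 \|E_kf\|\lesssim\|\psi(2^k\cL)f\|.
\end{equation}
Consequently $\sum_k\|E_kf\|^2\lesssim\|f\|^2$. As $|T_\circ P_{2^k}f|\le T_\circ\sup_u|P_uf|$, Stein's maximal theorem yields
\begin{equation}\label{eq:L2}
 \big\|\max_k|T_kf|\big\|_2\lesssim\|f\|_2,\qquad|\zeta|\le\delta.
\end{equation}

\emph{Step 3: real $\zeta$ and $p<2$.} Now the $T_k$ are Markov operators. Let $B\in[1,J]$ be the least constant $B\geq 1$ with $\|\max_k|T_kf|\|_p\le B\|f\|_p$. Put $\Delta_l=P_{2^l}-P_{2^{l+1}}$ for $l\in\Z$. By \eqref{eq:Ek}, $E_k$ vanishes on $\ker\cL$, so $E_kf=\sum_lE_k\Delta_{k+l}f$. Therefore
\[
 \max_k|E_kf|\le\sum_{l\in\Z}S_lf,\qquad S_lf=\Big(\sum_k|E_k\Delta_{k+l}f|^2\Big)^{1/2}.
\]
We have $0\le e^{-u}-e^{-2u}\le\psi(u)^2$ and $\psi(u)\psi(2^lu)\le2^{-|l|/2}$. So \eqref{eq:Ek} and the spectral theorem give $\|S_lf\|_2\lesssim2^{-|l|/2}\|f\|_2$.

The map $(g_k)\mapsto(E_kg_k)$ has norm at most $2$ on $L^1(\ell^1)$. By positivity of $T_k$ and $T_\circ P_{2^k}$, it has norm $O(B)$ on $L^p(\ell^\infty)$. Hence it has norm $O(B^{1/2})$ on $L^{p_1}(\ell^2)$, where $2/p_1=1+1/p$. Moreover $\sum_l|\Delta_lf|^2\le\int_0^\infty u|\partial_uP_uf|^2\dd u$. Stein's square function estimate now gives $\|S_lf\|_{p_1}\lesssim B^{1/2}\|f\|_{p_1}$.

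Since $1<p_1<p<2$, interpolation shows that $\|S_lf\|_p\lesssim B^{1/2}2^{-c|l|}\|f\|_p$ for some $c=c(p)>0$. Summing over $l$, we find $B\lesssim1+B^{1/2}$. Thus $B\lesssim1$.

\emph{Step 4: complex $\zeta$.} Put $\zeta=\delta\tanh(\pi z/4)$. This maps the strip $|\operatorname{Im}z|\le1$ into the disc $|\zeta|\le\delta$, and it maps the real axis into itself. For a measurable choice of indices $k(x)$, the operators $f\mapsto T_{k(x)}f(x)$ form a bounded analytic family on the strip. They are uniformly bounded on $L^2$ by \eqref{eq:L2}. For real $z$ they are uniformly bounded on $L^{p_0}$, $p_0=(1+p)/2$, by Step 3.

By Stein's interpolation theorem they are uniformly bounded on $L^{p_\vartheta}$ when $|\operatorname{Im}z|=\vartheta$, where $1/p_\vartheta=(1-\vartheta)/p_0+\vartheta/2$. For small $\vartheta$ we have $p_\vartheta\le p\le2$. Hence there is $\varepsilon>0$ such that $\|\max_k|T_kf|\|_p\lesssim\|f\|_p$ for each fixed $|\zeta|\le8\varepsilon$. Cauchy's formula on the circle $|\zeta|=8\varepsilon$ then gives
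\begin{equation}\label{eq:discs}
 \Big\|\max_k\ \sup_{|w-t_k|\le4\varepsilon\tau(t_k)}|\bK_wf|\Big\|_p\lesssim\|f\|_p .
\end{equation}

Finally, $\sigma$ is continuous and decreasing, with $|(\log\sigma)'|\asymp1/\tau$. So if $M$ is a large integer, each point $t+i\theta\tau(t)$ with $|\theta|\le\varepsilon$ lies within $4\varepsilon\tau(t')$ of some $t'$ with $\sigma(t')\in4^{\Z/M}$. These $t'$ form $M$ sequences, to whose finite segments \eqref{eq:discs} applies. This completes the proof.
\end{proof}

\subsection{Estimates in a single factor -- proof of Proposition~\ref{prop:sector}}

The next lemma passes from real to complex parameters.

\begin{lemma}\label{lem:pert}
Let $t$ be real. Suppose that $\cE_t\le A\cD_t$ and
\[
 |\langle(K_w-K_t)f,g\rangle|\le(8A)^{-1}\cE_t(f)^{1/2}\cE_t(g)^{1/2}.
\]
Then $\cE_t(f)\le2A\cD_w(f)$ and $\cE_t(K_wf)\le3A\cD_w(f)$.
\end{lemma}

\begin{proof}
Put $U=K_w-K_t$. Since $\cD_t$ is the form of $I-K_t^2$, we have $\cD_t(g)\le\|g\|^2$ and $\cD_t(K_tf)\le\cD_t(f)$. Hence $\|Uf\|\le\frac18\cD_t(f)^{1/2}$ and $|\langle Uf,K_tf\rangle|\le\frac18\cD_t(f)$. Expanding $\|K_tf+Uf\|^2$ gives $\cD_w(f)\ge\frac12\cD_t(f)$. Also $\cD_t(K_wf)^{1/2}\le\frac98\cD_t(f)^{1/2}$, and both claims follow.
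\end{proof}

Let $X$ belong to $\mathfrak G(D)$ or $\mathfrak L(D)$. Let $N_r$ be the Markov operator of averaging over balls of radius $r$, and put
\[
 Q_r(f)=\frac1{V(r)}\iint_{\rho(x,y)\le r}|f(x)-f(y)|^2=2\langle(I-N_r)f,f\rangle,\qquad\cE_t=\eta\,Q_R .
\]

\begin{lemma}\label{lem:chain}
For all $t>0$ we have
\[
 \frac{\eta}{V(R)}\iint e^{-\tau h(x,y)/2}|f(x)-f(y)|^2\lesssim\cE_t(f)\lesssim\cD_t(f).
\]
\end{lemma}

\begin{proof}
Let $r\ge R$ and $\rho(x,y)\le2r$. Along a geodesic choose points $x=z_0,z_1,\dots,z_8=y$, repetitions allowed, such that any point of $B(z_j,r/4)$ is within $r$ of any point of $B(z_{j+1},r/4)$. In a geodesic space we use steps of length at most $r/2$. In a graph we have $r\ge1$ and use steps of length at most $\max\{1,\lfloor r/2\rfloor\}$; for $r<4$ the balls are single vertices.

It follows that the kernel of $N_r^8$ at $(x,y)$ is at least $V(r/4)^7V(r)^{-8}\ge D^{-14}/V(2r)$. Since $I-N_r^8\le8(I-N_r)$, we get $Q_{2r}\le8D^{14}Q_r$. Now
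\[
 e^{-\tau h/2}\lesssim\sum_{j\ge0}e^{-2^{j-2}}\one_{\rho\le2^jR},\qquad V(2^jR)\le D^jV(R),
\]
and the first inequality follows by summing over $j$.

For the second, write $\cD_t(f)=\frac12\iint k(x,y)|f(x)-f(y)|^2$, where $k$ is the kernel of $K_t^2$. It suffices to show that $k(x,y)\gtrsim\eta/V(R)$ for $0<\rho(x,y)\le R$. If $t$ is sparse, use $k(x,y)\ge k_t(x,x)k_t(x,y)$. Otherwise integrate $k_t(x,z)k_t(z,y)$ over $z\in B(x,R)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sector}]
We verify (F) with $K_\circ=I$. Let $|w-t|\le\delta\tau$, where $\delta\le1/4$ is small. Then $|e^{-(w-t)h}-1|\lesssim\delta e^{\tau h/2}$, so \eqref{eq:basic} gives $Z(w)/Z(t)=1+O(\delta)$. Consequently
\begin{equation}\label{eq:kw}
 |k_w(x,y)-k_t(x,y)|\lesssim\delta\frac{\eta}{V(R)}e^{-\tau h/2},\qquad
 |k_w(x,y)|\lesssim\frac{\eta}{V(R)}e^{-\tau h/2}\qquad(x\ne y).
\end{equation}
The kernel $k_w$ is symmetric and $K_w1=1$. Hence
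\[
 \langle(I-K_w)f,g\rangle=\frac12\iint k_w(x,y)(f(x)-f(y))\overline{(g(x)-g(y))}.
\]
This identity, \eqref{eq:kw} and Lemma~\ref{lem:chain} give (F2). They also give
\[
 |\langle(K_w-K_t)f,g\rangle|\lesssim\delta\,\cE_t(f)^{1/2}\cE_t(g)^{1/2}.
\]
So Lemma~\ref{lem:pert} applies if $\delta$ is small enough, and it yields (F1). If $t$ is sparse, it also yields (F3), because then $\cE_{t'}=(\sigma(t')/\sigma(t))\cE_t$.

Suppose now that $t$ is not sparse, so that $\tau=t=R^{-q}$. Let $\rho(x,x')\le r\le R$. Apply the mean value theorem to $u\mapsto e^{-(w/t)u^q}$ between $\rho(x,y)/R$ and $\rho(x',y)/R$. Since $|w/t-1|\le1/4$, this gives
\[
 |k_w(x,y)-k_w(x',y)|\lesssim\frac rR\,\frac{e^{-\tau h(x,y)/2}}{V(R)} .
\]
The difference $k_w(x,\cdot)-k_w(x',\cdot)$ has integral zero. By the Cauchy--Schwarz inequality and \eqref{eq:basic},
\[
 |K_wf(x)-K_wf(x')|^2\lesssim\frac{r^2}{R^2V(R)}\int e^{-\tau h(x,y)/2}|f(y)-f(x)|^2\dd m(y).
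\]
Average over $x'\in B(x,r)$, integrate in $x$, and use Lemma~\ref{lem:chain}. The result is $Q_r(K_wf)\lesssim(r/R)^2\cE_t(f)$. Taking $r=R(t')$ and using (F1), we obtain (F3). Proposition~\ref{prop:tensor} now finishes the proof.
\end{proof}

\section{Spheres in powers of finite graphs}\label{sec:sphere}

In this section constants may depend on $p$ and $X$.

\subsection{Distance degree regular graphs}

We may assume that $p\le2$. Let $\Delta$ be the diameter of $X$. We use two energies in place of $\rho^q$, namely $h=\rho$ and $h=\Delta-\rho$; the second one handles the large spheres. In both cases $h$ is symmetric, and for $0\le j\le\Delta$ the number $s_j$ of vertices $y$ with $h(x,y)=j$ is positive and independent of $x$. The level sets of $H=\sum_ih(x_i,y_i)$ are the spheres of $X^d$. The two values of $\E_0H$ add up to $d\Delta$. So it suffices to bound, for each choice of $h$, the maximal function over the sets $\{H=n\}$ with $0\le n\le\E_0H$.

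We take $t\ge0$, $\tau=1$ and $\sigma(t)=e^{-t}$, and verify (F). Let $S_j$ be the Markov operator of averaging over $\{h=j\}$, and put $K_\circ=S_0$. Then
\[
 K_w=S_0+\sum_{j=1}^\Delta c_j(w)(S_j-S_0),\qquad c_j(w)=\frac{s_je^{-wj}}{Z(w)}.
\]
For $|w-t|\le\delta$ with $\delta$ small, we have $|c_j(w)|\lesssim e^{-tj}$ and $|c_j(w)-c_j(t)|\lesssim\delta e^{-tj}$. For each $x$ choose a vertex $x^*$ with $h(x,x^*)=0$, and define the Dirichlet forms
\[
 \cE^j(f)=\sum_{x,y:\,h(x,y)\le j}|f(y)-f(x^*)|^2,\qquad\cE_t=\sum_{j=1}^\Delta e^{-tj}\cE^j .
\]
Keeping only the terms with $y'=x^*$ in the identity
\[
 \cD_t(f)=\frac12\sum_{x,y,y'}k_t(x,y)k_t(x,y')|f(y)-f(y')|^2,
\]
we see that $\cE_t\lesssim\cD_t$.

If $\cE^j(f)=0$, then $S_jf(x)=f(x^*)=S_0f(x)$ for all $x$. Thus the self-adjoint operator $S_j-S_0$ vanishes on the null space of $\cE^j$. As $X$ is finite, this implies
\[
 |\langle(S_j-S_0)f,g\rangle|\lesssim\cE^j(f)^{1/2}\cE^j(g)^{1/2}.
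\]
Summing over $j$ gives (F2) and, for small $\delta$, the hypothesis of Lemma~\ref{lem:pert}. That lemma gives (F1). Together with $\cE_{t'}\le e^{t-t'}\cE_t$ it also gives (F3). So $\bK_*^\varepsilon$ is bounded on $\ell^p(X^d)$, uniformly in $d$, by Proposition~\ref{prop:tensor}.

Given $1\le n\le\E_0H$, choose $t\ge0$ with $\E_tH=n$. The variable $h$ is bounded, $\PP_t(h=0)\asymp1$, and $\PP_t(h=1)\asymp\E_th\asymp\Var h\asymp e^{-t}$. So Lemma~\ref{lem:prob} applies, with $\kappa\asymp n$. By its parts (i) and (iii) and by Lemma~\ref{lem:dom}, the average of $f\ge0$ over $\{H=n\}$ is $O(\bK_*^\varepsilon f)$ once $n$ exceeds a constant. The remaining $O(1)$ averages are contractions. This proves the first part of Theorem~\ref{thm:sphere}.

\subsection{All other graphs}

Suppose that $X$ is not distance degree regular. Then for some $t>0$ the function $Z(x)=\sum_ye^{-t\rho(x,y)}$ is not constant. Let $K$ be the operator with kernel $e^{-t\rho(x,y)}/Z(x)$, and let $y_0$ maximize $Z$. Then $K1=1$ and
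\[
 \gamma:=\sum_x\frac{e^{-t\rho(x,y_0)}}{Z(x)}>\sum_x\frac{e^{-t\rho(x,y_0)}}{Z(y_0)}=1 .
\]
For $f=1+u\one_{\{y_0\}}$ we have $\|Kf\|_p^p-\|f\|_p^p=p(\gamma-1)u+O(u^2)$. So $\lambda=\|Kf\|_p/\|f\|_p>1$ for some small $u>0$. The kernel of $K^{\otimes d}$ is a decreasing function of the distance from $x$ and has total mass one. Hence $(Kf)^{\otimes d}\le\mathcal M_*f^{\otimes d}\le\mathcal A_*f^{\otimes d}$, and both norms are at least $\lambda^d$. This completes the proof of Theorem~\ref{thm:sphere}.\qed

\section{Euclidean balls in arbitrary lattices}\label{sec:lattice}

\subsection{Gaussians on a lattice}

Let $\Lambda^*$ be the dual lattice and $\mu=\mu(\Lambda)$. For $\operatorname{Re}v>0$ put
\[
 \Psi(v,\xi)=\sum_{y\in\Lambda^*}e^{-\pi^2v|y+\xi|^2}.
\]
By Poisson summation,
\begin{equation}\label{eq:poisson}
 \sum_{x\in\Lambda}e^{-|x|^2/v}e^{2\pi ix\cdot\xi}=\frac{(\pi v)^{d/2}}{\det\Lambda}\Psi(v,\xi).
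\end{equation}
For $v>0$, the normalized Gaussian average $\Gamma_v$ with weight $e^{-|x|^2/v}$ therefore has the multiplier $m_v(\xi)=\Psi(v,\xi)/\Psi(v,0)\in(0,1]$. Regev and Stephens-Davidowitz \cite[Proposition~4.2]{RSD} proved that, for every lattice and every $\xi$,
\begin{equation}\label{eq:mono}
 v\mapsto m_v(\xi)\text{ is nonincreasing.}
\end{equation}
We combine this with the classical $TT^*$ method of Kolmogorov, Seliverstov and Plessner.

\begin{lemma}\label{lem:gauss}
For every lattice, $\|\sup_{v>0}|\Gamma_vf|\|_2\le2\|f\|_2$.
\end{lemma}

\begin{proof}
Let $v_1<\dots<v_J$, $T_j=\Gamma_{v_j}$ and $T_{J+1}=0$. By duality it suffices to show that $G=\sum_jT_jg_j$ satisfies $\|G\|\le2\|g\|$ whenever $g_j\ge0$ and $g=\sum_jg_j$. Put $W_l=\sum_{j\le l}g_j$, so that $G=\sum_l(T_l-T_{l+1})W_l$. By \eqref{eq:mono} the multipliers of $T_l-T_{l+1}$ are nonnegative, and their sum is at most $1$. The Cauchy--Schwarz inequality on the Fourier side and the positivity of the kernels give
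\[
 \|G\|^2\le\sum_l\langle(T_l-T_{l+1})W_l,W_l\rangle=\sum_{i,j}\langle T_{\max\{i,j\}}g_i,g_j\rangle\le2\langle G,g\rangle.\qedhere
\]
\end{proof}

Fix $0<a\le1$, and put $k=\sqrt d/a^2$ and $v_0=\mu^2/k$. If $|z|\le\mu$, then symmetrizing in $x$ gives
\[
 \sum_{x\in\Lambda}e^{-|x+z|^2/v}\ge e^{-\mu^2/v}\sum_{x\in\Lambda}e^{-|x|^2/v}.
\]
Averaging over $z$ in the Voronoi cell and using \eqref{eq:poisson}, we get $0\le\log\Psi(v,0)\le\mu^2/v$. The function $\log\Psi(v,0)$ is convex and decreasing, so
\begin{equation}\label{eq:logder}
 |v\,\partial_v\log\Psi(v,0)|\le2\log\Psi(v/2,0)\le8k\qquad(v\ge v_0/2).
\end{equation}
In particular, for $v\ge v_0$ and complex $|z|\le1/2$,
\begin{equation}\label{eq:growth}
 |\Psi(v(1+z),\xi)|\le\Psi(v(1+\operatorname{Re}z),0)\le e^{16k|\operatorname{Re}z|}\Psi(v,0).
\end{equation}
Let $F_{v,\zeta}$ be the operator with multiplier $\Psi(v(1+\zeta),\xi)/\Psi(v,0)$, and put $\varepsilon=1/400$.

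\begin{lemma}\label{lem:complex}
For $|\zeta|\le\varepsilon$ we have $\|\sup_{v\ge v_0}|F_{v,\zeta}f|\|_2\le Ce^{Ck|\zeta|}\|f\|_2$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\beta=|\zeta|+\varepsilon/k\le1/200$ and $v_j=v_0(1+\beta)^j$ for $j\ge0$. Let $G_j(z)$ be the operator with multiplier
\[
 g_j(z,\xi)=\frac{\Psi(v_j(1+z),\xi)-m_{v_j}(\xi)\Psi(v_j(1+z),0)}{\Psi(v_j,0)}.
\]
By \eqref{eq:growth}, $|g_j|\le2e^{Ck\beta}$ on the disc $|z|\le100\beta$. On its real diameter, \eqref{eq:mono} gives the better bound
\[
 |g_j(z,\xi)|\le e^{Ck\beta}o_j(\xi),\qquad o_j=m_{v_j(1-100\beta)}-m_{v_j(1+100\beta)}\in[0,1].
\]
The intervals involved have bounded overlap, so $\sum_jo_j(\xi)\le C$. From a point with $|z|\le6\beta$, the diameter has harmonic measure at least $1/2$ in the half-disc containing that point. The two-constants theorem then gives $|g_j(z,\xi)|\le2e^{Ck\beta}o_j(\xi)^{1/2}$ for $|z|\le6\beta$. By Plancherel's theorem and Cauchy's formula on $|z|=6\beta$,
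\[
 \sum_j\Big\|\sup_{|z|\le3\beta}|G_j(z)f|\Big\|_2^2\le Ce^{Ck\beta}\|f\|_2^2 .
\]
If $v_j\le v\le v_{j+1}$, then $v(1+\zeta)=v_j(1+z)$ with $|z|\le3\beta$. By \eqref{eq:logder} and \eqref{eq:growth},
\[
 |F_{v,\zeta}f|\le e^{Ck\beta}\big(|G_j(z)f|+|\Gamma_{v_j}f|\big).
\]
Lemma~\ref{lem:gauss} finishes the proof, since $k\beta\le k|\zeta|+1$.
\end{proof}

\subsection{Proof that $\mathsf N_p(a)$ is finite}

It suffices to consider $p=2$, $a\le1$ and $f\ge0$. We may also assume that $d$ is large in terms of $a$, because in bounded dimensions the Besicovitch covering theorem gives a bound for all lattices.

For a large absolute constant $b$, the function
\[
 \varphi(u)=\Big(1-\frac{u^2}{b^2}\Big)\Big(\frac{\sin(\varepsilon u/4)}{\varepsilon u/4}\Big)^4
\]
has positive integral. It satisfies $\varphi\le\one_{[-b,b]}$, and $\varphi(u)=\int_{-\varepsilon}^\varepsilon\tilde\varphi(\theta)e^{-i\theta u}\dd\theta$ with $\tilde\varphi$ continuous and $\tilde\varphi(0)>0$.

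Given $r\ge ad^{1/4}\mu$, define $t=1/v$ by $tr^2=d/2+b$. Then $v\ge r^2/d\ge v_0$. Apply Lemma~\ref{lem:dom} with $H=|x-y|^2$, $s=r^2$ and $\tau=t$. Put $\zeta(\theta)=(1+i\theta)^{-1}-1$. By \eqref{eq:poisson} and the bound $|1+i\theta|^{-d/2}\le e^{-d\theta^2/8}$,
\[
 M_r^\Lambda f\le\frac C\cZ\int_{-\varepsilon}^\varepsilon e^{-d\theta^2/8}|F_{v,\zeta(\theta)}f|\dd\theta .
\]
We have $|\zeta(\theta)|\le|\theta|$ and $\int e^{-d\theta^2/8+Ck|\theta|}\dd\theta\le C_ad^{-1/2}$. In view of Lemma~\ref{lem:complex}, it remains to prove that $\cZ\ge c_ad^{-1/2}$.

Note that $\cZ\ge e^{-2b}\,\E_t\varphi(tH-d/2)$. Let $\mathcal N=\pi^2v|y|^2$, where $y\in\Lambda^*$ is chosen with probability proportional to $e^{-\pi^2v|y|^2}$. By \eqref{eq:poisson},
\[
 \E_t\varphi(tH-d/2)=\int_{-\varepsilon}^\varepsilon\tilde\varphi(\theta)\,e^{i\theta d/2}(1+i\theta)^{-d/2}\,\E e^{-\zeta(\theta)\mathcal N}\dd\theta .
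\]
We have $|\zeta(\theta)+i\theta|\le\theta^2$. By \eqref{eq:logder} and \eqref{eq:growth}, $\E[\mathcal Ne^{\theta^2\mathcal N}]\le16ke^{16k\theta^2}$. So replacing $-\zeta(\theta)$ by $i\theta$ changes the integral by $O(kd^{-3/2})$. Now substitute $\theta=u/\sqrt d$. The factor $e^{i\theta d/2}(1+i\theta)^{-d/2}$ tends to $e^{-u^2/4}$, and dominated convergence gives
\[
 \sqrt d\ \E_t\varphi(tH-d/2)=2\sqrt\pi\,\tilde\varphi(0)\,\E e^{-\mathcal N^2/d}+o(1)\qquad(d\to\infty),
\]
uniformly in $\Lambda$ and $r$. Finally, $\E\mathcal N\le8k$ by \eqref{eq:logder}. Hence $\E e^{-\mathcal N^2/d}\ge\frac12e^{-256/a^4}$, which gives the required bound on $\cZ$.\qed

\subsection{Sharpness of the threshold}

We use three classical facts. Let $L$ be a Haar-random lattice of determinant one in $\R^k$, $k\ge3$, and let $\phi\ge0$ be bounded with compact support. Then $\sum_{y\in L\setminus\{0\}}\phi(y)$ has mean $\int\phi$ \cite{Siegel} and variance at most $C\int\phi^2$, with $C$ absolute \cite{Rogers}. Moreover, for every lattice, $\mu(L)$ times the length of a shortest nonzero vector of $L^*$ is at most $k/2$ \cite{Ban}. Applying the mean value formula to $L^*$, we see that $\mu(L)\le C\sqrt k$ with probability at least $1-2^{-k}$.

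Fix $J$. Let $B$ be large in terms of $J$, and let $n$ be large in terms of both. Put $\ell=\lceil B\sqrt n\rceil$ and $k_j=(J+j)\ell$ for $1\le j\le J$. For $A\subseteq\{1,\dots,J\}$ write $k_A=\sum_{j\in A}k_j$. Then $k_A\le n$, and
\begin{equation}\label{eq:sep}
 |k_A-k_j|\ge\ell\qquad\text{whenever }A\ne\{j\}.
\end{equation}
Let $L_j\subset\R^{k_j}$ be independent random lattices as above. We shall take
\[
 \Lambda=\gamma\Z^n\oplus L_1\oplus\dots\oplus L_J
\]
with $\gamma>0$ small. Its rank is $d\le2n$.

For $y\in\bigoplus_jL_j$, let $\phi_r(y)$ be the volume of the $n$-dimensional ball of squared radius $(r^2-|y|^2)_+$. As $\gamma\to0$, the distribution of the $y$-component of a uniform point of $\Lambda\cap B(0,r)$ tends to the one proportional to $\phi_r$. Let $U_A(r)$ be the sum of $\phi_r(y)$ over those $y$ whose nonzero components are exactly the ones indexed by $A$. By Siegel's formula,
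\[
 \E\,U_A(r)=W_r(k_A),\qquad W_r(k)=\frac{(\pi r^2)^{(n+k)/2}}{\Gamma(\frac{n+k}2+1)} .
\]
For $0\le k\le n$ we have $\partial_k^2\log W_r(k)\le-1/(8n)$. Choose $r_j$ so that $W_{r_j}$ is maximal at $k_j$; then $r_j^2\asymp n$. Write $W^j=W_{r_j}(k_j)$. By \eqref{eq:sep},
\[
 W_{r_j}(k_A)\le e^{-B^2/16}W^j\qquad(A\ne\{j\}).
\]
In particular $\phi_{r_j}\le W_{r_j}(0)\le e^{-B^2/16}W^j$. So $U_{\{j\}}(r_j)$ has variance at most $Ce^{-B^2/16}(W^j)^2$. The part of $U_{\{j\}}(r_j)$ coming from $2L_j$ has mean $2^{-k_j}W^j$.

By the inequalities of Markov and Chebyshev, we can fix the lattices so that the following hold for every $j$:
\begin{itemize}
\item $\mu(L_j)\le C\sqrt{k_j}$ and $U_{\{j\}}(r_j)\ge W^j/2$;
\item the points $y$ outside $L_j\setminus2L_j$ have total $\phi_{r_j}$-weight at most $W^j/20$.
\end{itemize}
Thus $L_j\setminus2L_j$ carries more than $4/5$ of the $\phi_{r_j}$-weight. A random homomorphism $\chi_j:L_j\to\Z/2$ is nonzero at each point of this set with probability $1/2$. Fix one that is nonzero on at least half of its weight, and let $\chi=(\chi_1,\dots,\chi_J):\Lambda\to(\Z/2)^J$. For small $\gamma$, at least one third of the points of $\Lambda\cap B(0,r_j)$ are mapped to the $j$-th basis vector $e_j$.

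Let $f$ be the indicator function of $\ker\chi\cap B(0,T)$. Then $M_{r_j}^\Lambda f\ge1/3$ on $\chi^{-1}(e_j)\cap B(0,T-r_j)$, and these sets lie in $J$ distinct cosets of $\ker\chi$. Letting $T\to\infty$, we see that $\max_jM_{r_j}^\Lambda$ has norm at least $J^{1/p}/3$ on $\ell^p(\Lambda)$.

Finally, $\mu(\Lambda)^2\le\gamma^2n/4+C\sum_jk_j\le C_J\sqrt n$. Hence $r_j\ge a_Jd^{1/4}\mu(\Lambda)$ for some $a_J>0$. So $\mathsf N_p(a)\ge J^{1/p}/3$ for all $a\le a_J$, and the proof of Theorem~\ref{thm:lattice} is complete.\qed

\end{document}
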